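# Uniform convergence actions for all non-ℝ-covered pseudo-Anosov flows on atoroidal 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a pseudo-Anosov flow on a closed atoroidal 3-manifold either is an ℝ-covered Anosov flow or has a uniform bound on the number of closed orbits in a free homotopy class. This answers a question of Fenley. Together with his work on bounded flows, it determines exactly when the flow ideal boundary is a sphere on which the fundamental group acts as a uniform convergence group. It also shows that every pseudo-Anosov flow with a singular orbit on a closed hyperbolic 3-manifold is quasigeodesic.

## 1. Introduction

Let $\Phi$ be a pseudo-Anosov flow on a closed connected 3-manifold $M$. Anosov flows are allowed, and one-prongs are not. Let $G=\pi_1(M)$, and let $\mathcal O\cong\mathbb R^2$ be the orbit space of the lifted flow on $\widetilde M$.

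Fenley [F12] compactified $\mathcal O$ by a circle $\partial\mathcal O$. The *flow ideal boundary* $\mathcal R$ is the quotient of $\partial\mathcal O$ obtained by identifying the ideal points of each stable or unstable leaf.

We call $M$ *atoroidal* if $G$ contains no $\mathbb Z^2$. We call $\Phi$ *ℝ-covered* if it is Anosov and its stable and unstable leaf spaces in $\widetilde M$ are lines.

### Previous results

The main theorem of [F12] assumes that $\Phi$ has no perfect fits and is not a suspension Anosov flow. It states that $G$ acts as a uniform convergence group on the sphere $\mathcal R$, and as a convergence group on $\widetilde M\cup\mathcal R$. Fenley later weakened the hypothesis.

**Fenley's theorem** [F16, Theorems A, E, F, G]. *Suppose that $M$ is atoroidal and that the number of closed orbits in a free homotopy class is uniformly bounded. Then $\mathcal R$ is a 2-sphere on which $G$ acts as a uniform convergence group. Moreover, $G$ is Gromov hyperbolic, $\widetilde M\cup\mathcal R$ is equivariantly homeomorphic to the Gromov compactification, and $\Phi$ is quasigeodesic.*

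This is the atoroidal form of the theorem. Fenley's definition of a bounded flow has two further clauses, which serve to exclude tori; compare [F22, §1.2].

In [F16, §10] he asked whether an unbounded pseudo-Anosov flow on an atoroidal manifold must be an ℝ-covered Anosov flow. In [F22] he proved this for flows without singular orbits. To my knowledge, the case of singular flows has remained open. In a different direction, Manning, Schleimer and Segerman [MSS] proved a cusped analogue of [F12] for veering triangulations.

### New results

We answer Fenley's question in full.

**Theorem A.** *Suppose that $M$ is atoroidal and $\Phi$ is not ℝ-covered. There is a constant $K$ such that every nontrivial element of $G$ fixes at most $K$ points of $\mathcal O$. Consequently, each free homotopy class contains at most $K$ closed orbits.*

Combined with Fenley's theorem, this gives the main theorem of [F12] under a necessary and sufficient hypothesis.

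**Theorem B.** *For a pseudo-Anosov flow $\Phi$ on a closed 3-manifold $M$, the following are equivalent.*

1. *$M$ is atoroidal and $\Phi$ is not ℝ-covered.*
2. *$\mathcal R$ is a 2-sphere on which $G$ acts as a uniform convergence group.*
3. *$G$ is Gromov hyperbolic and $\Phi$ is quasigeodesic.*

*When these hold, $\widetilde M\cup\mathcal R$ is equivariantly homeomorphic to the Gromov compactification, and $G$ acts on it as a convergence group.*

**Corollary C.** *Let $\Phi$ be any pseudo-Anosov flow with a singular orbit on a closed hyperbolic 3-manifold. Then $\Phi$ is quasigeodesic, and there is a continuous equivariant surjection $\partial\mathcal O\to S^2_\infty$. Every foliation transverse or almost transverse to $\Phi$ has the continuous extension property.*

### Method

Large free homotopy classes give long strings of lozenges. We show that long strings stay away from singular and nonseparated leaves, so that they limit to bi-infinite strings. We then choose an outermost lozenge along a singular or nonseparated leaf. Its string crosses no other string, and a counting argument based on expansivity gives a contradiction.

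The plan of passing to bi-infinite strings and finding one without crossings comes from [F22]. There it is carried out with leafwise hyperbolic metrics, convex hulls and essential laminations. Our argument takes place in the orbit space and uses no results of [F22], so it also reproves the Anosov case.

Lemma 1 extends an observation familiar for periodic chains; see [BF]. Lemma 3 is modelled on the finiteness of boundary leaves of a geodesic lamination.

## 2. Background

Until Section 8, $M$ is atoroidal and orientable, and $\Phi$ is not ℝ-covered. Fix an orientation of $\mathcal O$; it is preserved by $G$. Let $\Theta:\widetilde M\to\mathcal O$ be the projection. Write $s(x)$ and $u(x)$ for the stable and unstable leaves through $x\in\mathcal O$.

### Terminology

A *product map* is a continuous injection of a product of two intervals into $\mathcal O$ that sends horizontal segments into stable leaves and vertical segments into unstable leaves. We also allow vertices to be deleted from the domain. A *rectangle* is the image of a compact square under a product map.

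We take product maps to preserve orientation. The words right, up, NE and so on are then defined up to a half turn.

The leaves through $x$ divide a neighbourhood of $x$ into quadrants. A quadrant is *positive* if it contains a rectangle with SW vertex $x$, and *negative* otherwise. A *frame* at a nonsingular point is a choice of one of its two positive quadrants as the NE quadrant. Framed points form a double cover of the nonsingular part of $\mathcal O$.

A stable ray and an unstable ray make a *perfect fit* if they contain the two sides adjacent to the missing vertex of a proper product map defined on a closed square minus one vertex. The two leaves are then disjoint. A ray makes a perfect fit with at most one leaf on each of its sides.

Suppose that a stable and an unstable ray from $x$ make perfect fits with an unstable and a stable ray from $y$. The four rays then bound an open set, a *lozenge*, with *corners* $x$ and $y$. Its closure is the image of a proper product map defined on a closed square minus two opposite vertices. Its *sides* are the four open rays.

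Each quadrant at $x$ contains at most one lozenge with corner $x$. A lozenge is *positive* if its corners are its SW and NE vertices, and *negative* otherwise.

A sequence of leaves *converges to* a leaf $\ell$ of the same foliation if it contains points converging to a point of $\ell$. Distinct limits of one sequence are called *nonseparated*.

### Standard facts

For (P1)–(P5), see [F99, §4, especially Theorems 4.8–4.10], the summary in [F12, §2], and [BF, BM].

**(P1)** Leaves are properly embedded lines or properly embedded $k$-prongs, $k\ge3$. A stable and an unstable leaf meet at most once. If two stable leaves both meet two unstable leaves, the four leaves bound a rectangle.

**(P2)** No product map on $[0,1]\times[0,\infty)$ or $[0,\infty)\times[0,1]$ is proper on every half-line. Such a product region would force $\Phi$ to be a suspension Anosov flow, and $M$ would be toroidal.

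**(P3)** Point stabilizers are trivial or infinite cyclic. In the latter case the point is *periodic*. Singular points are periodic and form finitely many $G$-orbits. A leaf contains at most one periodic point, and a nontrivial element preserving a leaf fixes a point on it.

For periodic $p$, the subgroup fixing $p$ and all its prongs has a generator $g_p$ that contracts $s(p)$ towards $p$ and expands $u(p)$.

**(P4)** Call $C(p)=\operatorname{Fix}(g_p)$ the *cluster* of $p$. It consists of the points joined to $p$ by finite chains of lozenges, and it contains the fixed points of all nontrivial powers of $g_p$. With lozenges as edges, it is a locally finite tree. For $q\in C(p)$ we have $g_q=g_p^{\pm1}$.

If a leaf through a point of $C(p)$ makes a perfect fit with a leaf $\ell$, then $g_p$ preserves $\ell$. Hence $\ell$ also passes through a point of $C(p)$.

**(P5)** A *pivot* is a periodic point that is a corner of two lozenges in neighbouring quadrants. Each leaf that is nonseparated from another passes through the cluster of a pivot. There are finitely many $G$-orbits of such leaves. Since $M$ is atoroidal, a sequence of leaves converges to at most finitely many leaves.

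There are also finitely many $G$-orbits of pivots. Indeed, the side shared by the two lozenges at a pivot makes perfect fits with two nonseparated leaves, and each leaf makes only finitely many perfect fits.

**(P6)** Since $M$ is atoroidal, $\Phi$ is transitive [Mo, BBM]. Hence $G\cdot s(p)$ and $G\cdot u(p)$ are dense for every periodic $p$ [Ia, Proposition 2.39].

**(P7)** We use the usual contraction and expansivity properties of the flow [Mo, BM]. Lift a metric from $M$, and write $\Phi_t$ also for the lifted flow. For $m\in\widetilde M$ and $z\in\mathcal O$, let $d(m,z)$ be the distance from $m$ to the orbit $z$.

* If $z\in s(\Theta m)$, then $d(\Phi_t m,z)\to0$ as $t\to+\infty$. The convergence is uniform when $m$ ranges over a compact set and $\Theta m,z$ lie on a horizontal segment of a fixed rectangle.
* There is $\varepsilon_0>0$ such that, if $d(\Phi_t m,z)\le\varepsilon_0$ for all $t\ge0$, then $z\in s(\Theta m)$.

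The same statements hold for unstable leaves with time reversed.

A point is *special* if it is singular or a pivot. Special points form finitely many $G$-orbits. They exist, because a non-ℝ-covered Anosov flow has nonseparated leaves.

## 3. Strings and linking

A *string* is a finite or infinite sequence of lozenges $L_i$, with corners $x_i,x_{i+1}$, such that each inner corner $x_i$ is nonsingular and $L_{i-1},L_i$ lie in opposite quadrants at $x_i$. All its lozenges have the same sign. Reversing the orientation of $\mathcal O$ exchanges the signs, so results about positive strings also hold for negative ones.

Let $Q_k^-$ and $Q_k^+$ be the components of $\mathcal O\setminus(s(x_k)\cup u(x_k))$ containing $L_{k-1}$ and $L_k$. The leaves of $x_{k\pm1}$ are disjoint from those of $x_k$ and lie in $Q_k^\pm$. Hence $Q_{k+1}^+\subset Q_k^+$ and $Q_{k-1}^-\subset Q_k^-$. This gives the following separation property.

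**(S)** The leaves of different corners of a string are disjoint. If $i<k<j$, each leaf of $x_k$ separates the leaves of $x_i$ from those of $x_j$. In particular, no unstable leaf meets both $s(x_i)$ and $s(x_j)$ when $|i-j|\ge2$.

Two points are *linked* if they are the SW and NE vertices of a rectangle. If $x$ is an inner corner of a positive string, the points linked with $x$ are exactly the points of the two lozenges of the string at $x$.

**Lemma 1.** *Let $L$ be a positive lozenge with NE corner $y$. All directions refer to $L$.*

(a) *A point of $L$ is not a corner of a negative lozenge. In particular, it is not special.*

(b) *If $z\in L$ is the SW corner of a lozenge $L'$, then $y\in L'$.*

(c) *Suppose that the sides of $L$ lie in nonsingular leaves. Let $z$ lie on the right, left, top or bottom side of $L$ and be the SW corner of a lozenge $L'$. Then $y$ lies, respectively, on the left, top, bottom or right side of $L'$.*

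*Proof.* In any lozenge, each leaf crossing a stable side meets each leaf crossing an unstable side, and they meet inside the lozenge.

Let $z\in L$. Rays going right and down from $z$ cross the right and bottom sides of $L$. The leaves containing these sides are disjoint, so there is no lozenge in the SE quadrant of $z$. The NW quadrant is treated in the same way. A pivot is a corner of lozenges of both signs, and $L$ contains no singular point. This proves (a).

Rays going right and up from $z$ cross $u(y)$ and $s(y)$. This proves (b).

In (c), the right and top cases are immediate. Suppose that $z$ is on the left side. By uniqueness of perfect fits, the top side of $L'$ lies in $s(y)$. The leaf $u(y)$ crosses the bottom side of $L'$, so it also crosses the top side, necessarily at $y$. The bottom case is symmetric. ∎

We also use the lemma after a half turn. Let $(L_i)$ and $(L_i')$ be positive strings, with corners $x_i$ and $z_i$. Suppose that $z_0\in L_0$, and index both strings in the NE direction. Repeated use of (b) gives

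$$z_i\in L_i\qquad\text{and}\qquad x_{i+1}\in L_i' \tag{1}$$

in both directions, for as long as both strings continue.

**Lemma 2.** *Each periodic point $p$ has an open neighbourhood $U_p$ in which every point $z$ satisfies one of the following.*

(i) *$z$ lies on a leaf of $p$.*

(ii) *$z$ is linked with $p$.*

(iii) *$s(z)$ meets $u(p)$, and $z,g_pz$ are the SW and NE vertices of a rectangle. Moreover, $g_p$ takes the NE quadrant of $z$ to the NE quadrant of $g_pz$.*

*Proof.* Points near $p$ in an open positive quadrant satisfy (ii). In a negative quadrant, choose a rectangle with SE vertex $p=(0,0)$ and coordinates $a\le0\le b$. Near $p$ we have $g_p(a,b)=(f_1(a),f_2(b))$, where $f_1,f_2$ are increasing. By (P3), $f_1(a)>a$ for $a<0$ and $f_2(b)>b$ for $b>0$. This gives (iii). ∎

## 4. Monotone invariant sets

Let $X$ be a set of framed points and $R$ a rectangle with chosen coordinates. We write $X\cap R$ for the points of $R$ that belong to $X$ when given the frame of $R$.

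Call $X$ *monotone* if:

* it is closed, $G$-invariant, and does not accumulate at a singular point;
* for every rectangle $R$, no two points of $X\cap\operatorname{int}R$ have both coordinates strictly increasing from one to the other.

If no two points of a set are linked, its closure satisfies the second condition.

A point $x\in X$ is *exposed* if, in some small rectangle around $x$ with the frame of $x$, the closed NW quadrant of $x$ contains no other point of $X$.

**Lemma 3.** *Let $X$ be monotone.*

(a) *The exposed points form finitely many $G$-orbits.*

(b) *If $x$ is exposed and not periodic, then $X$ has another point on $u(x)$, above $x$.*

*Proof.* The set of points of $\widetilde M$ lying over $X$ is closed, has compact quotient, and avoids the singular orbits. We can therefore choose finitely many compact local sections of the flow with the following properties.

* Each projects homeomorphically to a rectangle, with coordinates $[-2,2]^2$, lying in the interior of a larger rectangle.
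* Every point over $X$ reaches the central part $[-1,1]^2$ of a translate of one of these sections in time of absolute value less than $1$.

Include each section with both frames, and call the translates *boxes*. We identify boxes with their projections and use the $\ell^1$ distance in their coordinates.

Let $x\in X$, and let $m(t)$ be its orbit. For each $k\in\mathbb Z$, choose a time $t_k$ with $|t_k-k|<1$ and a box $B_k$, framed like $x$, whose central part contains $m(t_k)$.

Since $G$ acts properly on $\widetilde M$, the possible pairs $(B_k,B_{k+1})$ form finitely many $G$-orbits. By compactness there is $\delta\in(0,1)$, independent of $x$ and $k$, such that:

* the $\delta$-neighbourhood of $x$ in $B_k$ lies in both $B_{k-1}$ and $B_{k+1}$;
* every $y$ in this neighbourhood satisfies $d(m(t),y)\le\varepsilon_0$ for $|t-t_k|\le2$.

In a box $B$ with coordinates $(a,b)$, the compact set $X\cap B$ is linearly ordered from SE to NW. The distance between two of its points is the difference of their values of $b-a$. Call a point *bad for $B$* if it is the last point, or if it has an immediate successor at distance at least $\delta$. Each box has at most $1+8/\delta$ bad points.

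Suppose that $x$ is exposed and is not bad for $B_k$. Then it has an immediate successor $y_k$ at distance less than $\delta$. The possibly degenerate rectangle spanned by $x$ and $y_k$ lies in $B_{k\pm1}$ and contains no other point of $X$. Thus $y_k$ is also the immediate successor of $x$ in $B_{k\pm1}$.

If $x$ is bad for no $B_k$, all the $y_k$ equal one point $y\ne x$. Then $d(m(t),y)\le\varepsilon_0$ for every $t$. By (P7), $y\in s(x)\cap u(x)=\{x\}$, a contradiction. So every exposed point is bad for some box. This proves (a).

If $x$ is bad for infinitely many $B_k$, two distinct points $m(t_k)$ are $G$-translates of each other, so $x$ is periodic. Hence, for nonperiodic exposed $x$, the points $y_k$ exist and equal a single point $y$ for all sufficiently negative $k$. By (P7), $y\in u(x)$. It lies in the closed NW quadrant of $x$, so it is above $x$. This proves (b). ∎

## 5. Special clusters are finite

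**Lemma 4.** *An infinite embedded path in a cluster meets each $G$-orbit only finitely many times.*

*Proof.* Otherwise, by local finiteness, some $h\in G$ takes an edge of the path to a later edge, preserving the direction of the path. Then $h$ preserves the cluster $C(p)$ and acts on this tree as a nontrivial translation.

By (P4), $h$ normalizes $\langle g_p\rangle$, so $h^2$ commutes with $g_p$. Since $g_p$ has infinite order and acts trivially on the tree, $h^2$ and $g_p$ generate $\mathbb Z^2$. This contradicts atoroidality. ∎

**Proposition 5.** *If $x_0,x_1,\dots$ are the corners of an infinite positive string and are periodic, then two points of*
$$X_0=G\cdot\{x_i:i\ge1\}$$
*are linked.*

*Proof.* Suppose not. Let $p$ be a singular point or a point of $X_0$. We claim that $U_p$ contains no point $z\in X_0\setminus\{p\}$.

Case (i) of Lemma 2 is impossible, since a leaf has at most one periodic point. Case (iii) is excluded by assumption. Case (ii) is excluded by assumption if $p\in X_0$. If $p$ is singular, case (ii) would place it inside a lozenge at $z$, which is also impossible. This proves the claim.

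Thus the closure of $X_0$, taken with both frames, is monotone, and every point of $X_0$ is exposed in it. By Lemma 3(a), $X_0$ consists of finitely many $G$-orbits. This contradicts Lemma 4. ∎

**Proposition 6.** *The cluster of a special point is finite.*

*Proof.* Otherwise it contains an infinite embedded path starting at a special point. By Lemma 4, this path has a last special vertex $x_0$. The later vertices $x_1,x_2,\dots$ are neither singular nor pivots. The lozenges $L_0,L_1,\dots$ along this part of the path therefore form a string, which we may assume is positive.

By Proposition 5, there are $h\in G$ and $j,k\ge0$ with $hx_j\in L_k$. Choose such a relation with $k$ minimal.

Lemma 1(a) gives $j\ge1$, so $hx_j$ is a corner of lozenges in both its positive quadrants. By Lemma 1(b), one of them contains $x_k$. Hence $k\ge1$ as well. Applying Lemma 1(b) to that lozenge and the point $x_k$ shows that its other corner $hx_{j\pm1}$ lies in $L_{k-1}$. This contradicts the minimality of $k$. ∎

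Let $\Sigma$ be the union of the clusters of special points. There are finitely many such clusters up to $G$, so their cardinalities have a common bound $n_0$.

Call a leaf *exceptional* if it contains a point of $\Sigma$. Call a point *ordinary* if neither of its leaves is exceptional. By (P3)–(P5):

**(E)** A nonexceptional leaf is a line. It is the only limit of any sequence of leaves converging to it. It makes perfect fits only with nonexceptional leaves.

## 6. Limits of long strings

For $N\ge1$, let $\Lambda_N$ be the set of middle corners $z_0$ of positive strings with corners $z_{-N},\dots,z_N$. Define the closed $G$-invariant set

$$\Lambda=\bigcap_N\overline{\Lambda_N}.$$

Our goal is to prove that $\Lambda$ is empty.

**Proposition 7.** *If $N\ge2n_0+3$, every corner of a positive string $z_{-N},\dots,z_N$ is ordinary. Every point of $\Lambda$ is ordinary.*

*Proof.* Suppose that one corner has an exceptional leaf. Following perfect fits along the string, (P4) gives one leaf of each corner passing through the same special cluster. These leaves are disjoint by (S). Hence $2N+1\le n_0$, a contradiction.

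Next let $p\in\Sigma$. We show that $z_0\notin U_p$, using the cases of Lemma 2. Case (i) has just been excluded. Write $L_i$ for the lozenges of the string.

In case (ii), $p$ lies in $L_{-1}$ or $L_0$. Suppose that a vertex $q$ of $C(p)$ lies in $L_i$, and let $q'$ be a neighbouring vertex. By Lemma 1(a), the lozenge joining them is positive. Two applications of Lemma 1(b) put $q'$ in $L_{i-1}$ or $L_{i+1}$. In fewer than $n_0$ such steps we reach a special point inside a lozenge, contradicting Lemma 1(a).

In case (iii), put $g=g_p$ and index the string in the NE direction. By (1), for $0\le i<N$, the point $gz_i$ lies in $L_i$, and $gL_i$ lies in its NE quadrant.

Fix $i$ with $2\le i<N$. Let $H$ be the open half-plane bounded by the line $s(z_i)$ and containing $L_i$. Then $g\overline H\subset H$. Since $u(p)$ meets $s(z_0)$, property (S) gives $p\notin H$. Thus the increasing union
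$$W=\bigcup_{k\ge0}g^{-k}H$$
omits $p$, and so has a frontier point $w$.

Every connected neighbourhood of $w$ meets $g^{-k}s(z_i)$ for all large $k$. These leaves therefore converge to $s(w)$. Their set of limit leaves is $g$-invariant, and it is finite by (P5). So a power of $g$ preserves $s(w)$, and $s(w)$ contains a point $q\in C(p)$.

For large $k$, the leaf $g^{-k}s(z_i)$ follows the segment of $s(w)$ from $w$ to $q$ and meets $u(q)$. Since $gq=q$, the leaf $s(z_i)$ meets $u(q)$ too.

We have shown that each of the $N-2$ leaves $s(z_2),\dots,s(z_{N-1})$ meets one of at most $n_0$ unstable leaves. By (S), $N-2\le2n_0$, a contradiction.

Therefore $\Lambda\cap\Sigma=\varnothing$. If a point of $\Lambda$ lay on a leaf of $p\in\Sigma$, its iterates under $g_p$ or $g_p^{-1}$ would converge to $p$. This would put $p$ in $\Lambda$, so every point of $\Lambda$ is ordinary. ∎

Call an ordinary framed point *full* if every unstable leaf through its right ray meets every stable leaf through its up ray. An ordinary SW corner of a lozenge is full.

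**Lemma 8.**

(a) *If $x$ is full, its right ray makes a perfect fit, on its upper side, with a nonexceptional unstable leaf $u^*(x)$. This leaf meets every stable leaf through the open up ray of $x$. Symmetrically, the up ray makes a perfect fit with a nonexceptional stable leaf $s^*(x)$, which meets every unstable leaf through the open right ray.*

(b) *If full points $x_k$ converge to an ordinary framed point $x$, then $x$ is full, $u^*(x_k)\to u^*(x)$, and $s^*(x_k)\to s^*(x)$.*

*Proof.* Parametrize the right and up rays of $x$ by $a,b\in[0,\infty)$. Let $u_a$ and $s_b$ be the transverse leaves through the corresponding points.

(a) By (P1), $P(a,b)=u_a\cap s_b$ defines a product map on $[0,\infty)^2$.

For $b>0$, the arc $a\mapsto P(a,b)$ either is proper or converges to a point $e(b)\in s_b$. Let $B$ be the set of $b$ for which it converges. By (P2), $B$ is dense in $(0,\infty)$.

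Each leaf $u(e(b))$ is a limit of $u_a$ as $a\to\infty$, so there are finitely many such leaves. By (P1), the values of $b$ giving any one of them form an interval. Thus $B$ is a dense finite union of intervals. One of these contains some $(0,b_0]$. Let $u^*(x)$ be the corresponding leaf.

The map $P$ extends to $[0,\infty]\times[0,b_0]$ minus the vertex $(\infty,0)$. We check that the extension is proper. Suppose that a sequence tending to the missing vertex has images converging to $c\in\mathcal O$. By (E), $c\in s(x)$. But $c$ lies on or to the right of every $u_a$, and no point of $s(x)$ does.

So $u^*(x)$ makes a perfect fit with the right ray. By (E), it is nonexceptional and is the only limit of the $u_a$. Hence $B$ is a single dense interval, and $B=(0,\infty)$. The argument for $s^*(x)$ is symmetric.

(b) For fixed $a,b>0$ and large $k$, the leaves $u_a$ and $s_b$ meet the right and up rays of $x_k$. So they meet each other, and $x$ is full.

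Fix $b>0$. Let $I_k$ be the segment of $s_b$ from $u(x_k)$ to $u^*(x_k)$. For each $a>0$, it contains $P(a,b)$ when $k$ is large. Suppose that its right endpoint does not converge to $e(b)$. Then, along a subsequence, the interior of $I_k$ contains a fixed segment $[e(b),e']$ extending to the right of $e(b)$.

It follows that $s(x_k)$ meets both $u^*(x)$ and $u(e')$. Since $u^*(x)$ lies above $s(x)$, we have $s(x_k)=s_{b_k}$ with $b_k>0$ and $b_k\to0$. The rectangles bounded by $s_b$, $s_{b_k}$, $u^*(x)$ and $u(e')$ exhaust a product strip $[e(b),e']\times(0,b]$.

By (P2), some vertical arc of this strip converges to a point $c$ as its height tends to $0$. By (E), $c\in s(x)$. However, the strip lies in the closed half-plane bounded by $u^*(x)$ that is disjoint from $s(x)$. This is a contradiction.

Thus $u^*(x_k)\to u^*(x)$. The argument for $s^*$ is symmetric. ∎

A full point $x$ is the SW corner of a lozenge exactly when $u^*(x)$ meets $s^*(x)$. Their intersection is then the opposite corner.

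**Proposition 9.** *The set $\Lambda$ is the set of corners of bi-infinite positive strings. The corner opposite a framed point of $\Lambda$ depends continuously on that point.*

*Proof.* By Proposition 7 and Lemma 8(b), each point of $\Lambda$ is full with either frame. Let $T$ be the set of framed points $x\in\Lambda$ with $u^*(x)\cap s^*(x)=\varnothing$. It is $G$-invariant, and it is closed by Lemma 8(b). We show that it is empty.

Let $x\in T$, and use the notation of Lemma 8.

*No point $z=P(a,b)$ with $a\ge0$ and $b>0$ belongs to $\Lambda$.* Suppose that one does. Its right ray crosses $u^*(x)$. If $a>0$, its up ray crosses $s^*(x)$, so fullness of $z$ makes these two leaves meet. If $a=0$, then $s^*(z)=s^*(x)$ by uniqueness of perfect fits, and Lemma 8(a) again makes them meet. Both cases contradict $x\in T$. In particular, $T$ is monotone.

*The point $x$ is not periodic.* Otherwise $g_x$ fixes a point of $u^*(x)$. This point is not of the form $e(b)$, since $g_x$ preserves no $s_b$ with $b>0$. So the points $e(b)$ fill a half-line that is not all of $u^*(x)$, and they converge as $b\to\infty$ to some $c\in u^*(x)$. The leaves $s_b$ converge to both $s(c)$ and $s^*(x)$. By (E), $c\in s^*(x)$, a contradiction.

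Suppose that $T$ is nonempty. By (P6), some point of $T$ lies in the interior of a rectangle $R$ whose four sides lie in exceptional leaves. The compact set $T\cap R$ avoids $\partial R$. Its last point in the order from SE to NW is therefore exposed. By Lemma 3(b), this point is periodic or has another point of $T$ on its up ray. We have excluded both possibilities, so $T=\varnothing$.

Thus every framed point $x\in\Lambda$ is the SW corner of a lozenge. Choose $x_N\in\Lambda_N$ converging to $x$. By Lemma 8(b), the corners opposite $x_N$ converge to the corner opposite $x$. They lie in $\Lambda_{N-1}$, so their limit lies in $\Lambda$.

Iterating in both directions gives a bi-infinite string through $x$. The converse inclusion is immediate, and continuity follows from Lemma 8(b). ∎

## 7. An outermost lozenge

Assume, for a contradiction, that $\Lambda\ne\varnothing$. A *$\Lambda$-lozenge* is a lozenge of a bi-infinite positive string. Its sides lie in nonexceptional leaves. By Lemma 1(a), its closure contains no special point.

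Fix a special point $p$. By (P6), some open stable prong $\rho$ of $p$ meets a $\Lambda$-lozenge. Orient $\rho$ towards $p$ and call this direction right. This fixes the directions in every lozenge meeting $\rho$.

Each $\Lambda$-lozenge meeting $\rho$ crosses it from left side to right side, in an open interval $(\alpha,\beta)$ with $\alpha,\beta\in\rho$. Call such an interval a *chord*. The element $g_p$ preserves the set of chords and moves every point of $\rho$ to the right.

**Lemma 10.** *If $(\alpha,\beta)$ and $(\alpha',\beta')$ are chords with $\alpha<\alpha'\le\beta<\beta'$, then $(\alpha,\beta')$ is a chord.*

*Proof.* Let $L_0$ and $L_0'$ be the corresponding lozenges. Index their strings in the NE direction, with corners $x_i$ and $z_i$ respectively.

Suppose first that $\alpha'<\beta$. The bottom side of $L_0'$ crosses $u(\beta)$ below $\beta$, and hence crosses the right side of $L_0$. The leaf $u(z_0)=u(\alpha')$ also crosses $L_0$. So $z_0\in L_0$, and (1) gives $z_i\in L_i$ for all $i$.

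Suppose instead that $\alpha'=\beta$. Then $z_0$ lies on the right side of $L_0$. Apply Lemma 1(c) repeatedly, in both directions. It shows that $z_i$ lies on the right side of $L_i$ for even $i$, and on its top side for odd $i$.

Define
$$
(A_i,B_i)=
\begin{cases}
(u(x_i),\,s(z_i))& i\text{ even},\\
(s(x_i),\,u(z_i))& i\text{ odd}.
\end{cases}
$$
In both cases above, $A_i$ meets $B_i$ in a point $w_i$. The two ends of the line $A_i$ make perfect fits with $A_{i-1}$ and $A_{i+1}$, and likewise for $B_i$. Therefore $w_i$ and $w_{i+1}$ are the corners of a lozenge, and consecutive lozenges lie in opposite quadrants. These lozenges form a bi-infinite string.

The point $w_0$ lies on the left side of $L_0$, below $\alpha$. The lozenge from $w_0$ to $w_1$ lies in its NE quadrant, so it is positive. Its left and right sides lie in $u(\alpha)$ and $u(\beta')$. Its chord is $(\alpha,\beta')$. ∎

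**Lemma 11.** *Suppose that $(\alpha_k,\beta_k)$ are chords whose endpoints converge to distinct points $\alpha,\beta\in\rho\cup\{p\}$. Then $(\alpha,\beta)$ is a chord. In particular, $\beta\ne p$.*

*Proof.* Let $x_k$ be the SW corner of the corresponding lozenge. Thus $\alpha_k$ lies on the open up ray of $x_k$.

By (P7), the distance from the orbit $x_k$ to the orbit $\alpha_k$ tends to zero in backward time and exceeds $\varepsilon_0$ at some time. Choose a point $m_k$ over $x_k$ with $d(m_k,\alpha_k)=\varepsilon_0$.

Choose $h_k\in G$ taking $m_k$ into a fixed compact set. After passing to a subsequence, $h_km_k$ converges, $h_kx_k$ converges to a framed point $x\in\Lambda$, and $h_k\alpha_k$ converges to a point $\alpha'$. We have $\alpha'\ne x$, since otherwise $d(h_km_k,h_k\alpha_k)\to0$. By (E), $\alpha'\in u(x)$, so it lies on the open up ray of $x$.

Put $\beta'=s(\alpha')\cap u^*(x)$. The segment $[\alpha',\beta']$ crosses the lozenge of $x$ and contains no singular point, so it has a rectangle neighbourhood. By Lemma 8(b), $h_k\beta_k\to\beta'$, and this rectangle contains $h_k[\alpha_k,\beta_k]$ for large $k$. The segments $[\alpha_k,\beta_k]$ also lie in a fixed rectangle, along one of its horizontal sides.

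We claim that the $h_k$ take only finitely many values. Choose convergent sequences $v_k,v_k'\in\widetilde M$ over $\alpha_k$ and $h_k\alpha_k$, and write
$$h_kv_k=\Phi_{t_k}v_k'.$$

If $t_k\to+\infty$ along a subsequence, uniform contraction gives
$$d(v_k,\beta_k)=d(\Phi_{t_k}v_k',h_k\beta_k)\to0,$$
contradicting $\alpha\ne\beta$. If $t_k\to-\infty$ along a subsequence, it gives
$$d(v_k',h_k\beta_k)=d(\Phi_{-t_k}v_k,\beta_k)\to0,$$
contradicting $\alpha'\ne\beta'$. So the $t_k$ are bounded, and the claim follows from proper discontinuity.

Pass to a subsequence with $h_k=h$. The image under $h^{-1}$ of the lozenge of $x$ is a $\Lambda$-lozenge with chord $(\alpha,\beta)$. ∎

**Lemma 12.** *There is a chord $J$ that contains every chord whose closure meets $\overline J$.*

*Proof.* No chord $I=(\alpha,\beta)$ meets $g_pI$. Otherwise Lemma 10 would make $(\alpha,g_p^k\beta)$ a chord for every $k\ge0$. Since $g_p^k\beta\to p$, this would contradict Lemma 11.

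Fix a chord $J_0$. Every chord containing $J_0$ is therefore disjoint from $g_p^{-1}J_0$ and $g_pJ_0$, and lies between them. By Lemma 10, the chords containing $J_0$ are closed under finite unions. Their union $J$ is thus an increasing limit of chords within a compact segment of $\rho$. By Lemma 11, it is a chord.

If the closure of another chord meets $\overline J$, Lemma 10 gives a chord containing both. That chord contains $J_0$, so it equals $J$. ∎

**Proposition 13.** *The set $\Lambda$ is empty.*

*Proof.* Continue to assume otherwise. Let $J=(\alpha,\beta)$ be given by Lemma 12. Let $L$ be its lozenge and $x$ the SW corner of $L$.

*Step 1: no point of $\Lambda$ lies in $L$ or on its left side.*

Suppose that $z$ does. Since $\rho$ lies in an exceptional leaf, $z\notin\rho$. The leaf $u(z)$ meets $\rho$ in $[\alpha,\beta)$. There are three cases.

* If $z$ is below $\rho$, its NE lozenge meets $\rho$. The bottom side of that lozenge crosses the right side of $L$, so its chord contains $\beta$.
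* If $z\in L$ is above $\rho$, the chord of its SW lozenge similarly contains $\alpha$.
* If $z$ is on the left side of $L$ above $\rho$, the chord of its SW lozenge has right endpoint $\alpha$.

Each case contradicts the choice of $J$.

*Step 2: $x$ is exposed in $\Lambda$.*

Let $x'\in\Lambda\setminus\{x\}$ be close to $x$ and in its closed NW quadrant. By Step 1, $x'$ lies strictly to the left of $u(x)$. By Proposition 9, its NE lozenge has a chord whose left endpoint is slightly to the left of $\alpha$ and whose right endpoint is close to $\beta$. This contradicts the choice of $J$.

*Step 3: the contradiction.*

Let $(x_i)_{i\in\mathbb Z}$ be the corners of the string through $L$. If a point of $\Lambda$ lay in any lozenge of this string, (1) would give a point of $\Lambda$ in $L$. By Step 1, no $x_i$ is therefore linked with a point of $\Lambda$. In particular, no two points of $G\cdot\{x_i\}$ are linked.

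If $x$ is periodic, so are all the $x_i$, and this contradicts Proposition 5.

If $x$ is not periodic, let $X\subset\Lambda$ be the closure of the $G$-orbit of the framed point $x$. It is monotone, and $x$ is exposed in it by Step 2. Lemma 3(b) gives a point of $X$ on the open up ray of $x$. This ray is the left side of $L$, contradicting Step 1. ∎

## 8. Proofs of the main results

**Proof of Theorem A.** Suppose first that $M$ is orientable. The sets $\overline{\Lambda_N}$ are closed, nested and $G$-invariant, and some compact subset of $\mathcal O$ meets every $G$-orbit. By Proposition 13, $\Lambda_N$ is therefore empty for some $N$. Applying the same argument to negative strings and increasing $N$, we find that every string has at most $2N$ corners.

A cluster containing a special point has at most $n_0$ points. In any other cluster, each vertex is nonsingular and is a corner of at most two lozenges, which lie in opposite quadrants. Such a cluster is a single point or the set of corners of a string. So every cluster has at most
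$$K=\max(n_0,2N)$$
points.

If $g\ne1$ fixes $p$, some power of $g$ is a nontrivial power of $g_p$. Hence $\operatorname{Fix}(g)\subset C(p)$, and $|\operatorname{Fix}(g)|\le K$.

If $M$ is nonorientable, apply this result to its orientation cover, which has the same orbit space. If $g\ne1$ has a fixed point, then $g^2$ is a nontrivial element of the orientation subgroup, and $\operatorname{Fix}(g)\subset\operatorname{Fix}(g^2)$.

Finally, distinct freely homotopic closed orbits have distinct lifts fixed by a common nontrivial element of $G$. There are thus at most $K$ of them. The same bound holds if free homotopy is taken up to nonzero powers, since any finite collection then has lifts fixed by a common power. ∎

**Proof of Theorem B.** Assume (1). Theorem A verifies the hypothesis of Fenley's theorem. That theorem gives (2), (3), and the identification of $\widetilde M\cup\mathcal R$ with the Gromov compactification. A properly discontinuous isometric action on a proper hyperbolic space is a convergence action on its compactification, which gives the last assertion.

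Either (2) or (3) implies that $G$ is hyperbolic; for (2) this is Bowditch's theorem [Bo]. Hence $M$ is atoroidal. If $\Phi$ were ℝ-covered, it would then be of skew type. For such a flow, $\mathcal R$ is not Hausdorff [F12, Introduction], which excludes (2). Also, after passing to a finite cover, it has infinite free homotopy classes [F94]. It is therefore not quasigeodesic [F16, Main Theorem], which excludes (3). ∎

**Proof of Corollary C.** A flow with a singular orbit is not ℝ-covered, so Theorem B applies. The required surjection is the quotient map $\partial\mathcal O\to\mathcal R\cong S^2_\infty$. By [F09] (see also [FLT]), every foliation transverse or almost transverse to a quasigeodesic pseudo-Anosov flow on a closed hyperbolic 3-manifold has the continuous extension property. ∎
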